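\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{An error term in the Sato--Tate theorem over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This paper is about the rate of convergence in the Sato--Tate law for an elliptic curve over a CM field. In general the higher symmetric powers of such a curve are known to be automorphic only over extensions of uncontrolled size, and so the law has come without an error term.

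Let $E$ be an elliptic curve over a number field $F$, without complex multiplication over $\overline F$. For a prime $\fp$ of good reduction and of norm $|\fp|$, write the trace of Frobenius as $2|\fp|^{1/2}\cos\theta_\fp$ with $0\le\theta_\fp\le\pi$. For an interval $I\subseteq[0,\pi]$ put
$$\pi_I(x)=\#\{\fp: |\fp|\le x,\ \theta_\fp\in I\},\qquad \mu(I)=\frac2\pi\int_I\sin^2\theta\,d\theta.$$
The Sato--Tate conjecture asserts that
\begin{equation}\label{ST}
\pi_I(x)=(\mu(I)+o(1))\Li(x).
\end{equation}
For totally real $F$, the proof was completed by Barnet-Lamb, Geraghty, Harris and Taylor \cite{BGHT}. If the symmetric power $L$-functions of $E$ have the expected analytic properties and satisfy GRH, then by Murty \cite{Mu} and Bucur and Kedlaya \cite{BK},
$$\pi_I(x)-\mu(I)\Li(x)\ll x^{3/4}(\log x)^{1/2}.$$
An unconditional error term for $F=\Q$ became possible when Newton and Thorne \cite{NT1} proved that all the symmetric powers are automorphic over $\Q$ itself. Thorner \cite{Tr} deduced that
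$$\pi_I(x)-\mu(I)\Li(x)\ll \Li(x)\frac{\log\log x}{\sqrt{\log x}}.$$
The same input is now available for modular curves over totally real fields \cite{NT2}.

The situation is different when $F$ is an imaginary CM field, for instance an imaginary quadratic field. Here \eqref{ST} is a theorem of Allen, Calegari, Caraiani, Gee, Helm, Le Hung, Newton, Scholze, Taylor and Thorne \cite{ACC}. They show that each symmetric power becomes automorphic over some extension of $F$, supplied by a theorem of Moret-Bailly \cite{MB}. There has since been much progress on the modularity of $E$ itself \cite{CN}, \cite{OA}, but an error term requires uniformity in the symmetric power. As far as we know, no unconditional rate in \eqref{ST} has been obtained for a general curve over such a field. We will prove in Theorem \ref{main} that
\begin{equation}\label{rate}
\pi_I(x)-\mu(I)\Li(x)\ll \frac{\Li(x)}{(\log\log x)^{\delta}}
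\end{equation}
for some $\delta=\delta(F)>0$. We do not assume that $E$ is modular.

\subsection{Application to the least prime with a given angle}
Since \eqref{rate} is uniform in $I$, it gives an asymptotic formula in slowly shrinking intervals. Choosing $x$ so that the error is smaller than $\mu(I)\Li(x)$, we also obtain the following.

\begin{corollary}
Let $E$ be an elliptic curve without complex multiplication over an imaginary CM field $F$. For every interval $I$ of positive length there is a prime $\fp$ with $\theta_\fp\in I$ and
$$\log\log(3|\fp|)\ll_E\mu(I)^{-1/\delta}.$$
\end{corollary}

\subsection{Quantitative potential automorphy}
The main work is to make the first $M$ symmetric powers automorphic over CM extensions whose degree and logarithmic discriminant are at most $\exp(M^C)$. As in Taylor \cite{Ta} and in \cite{ACC}, we use Wiles's device of switching between two primes. This calls for a totally real point on a curve whose genus grows with $M$.

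The construction of such points from the compactness of the real Jacobian is due to Moret-Bailly \cite{MB}; see also Scheiderer \cite{Sc}. Baldi, Kummer and Plaumann \cite{BKP} have shown that the degree from which every divisor class contains a totally real divisor cannot be bounded in terms of the genus alone. Our curves, however, cover the line with fixed branch points, and Selberg's eigenvalue bound shows that they have logarithmic diameter. This allows us to quantify the construction.

Two further difficulties would each cost another logarithm in \eqref{rate}. The first is that Brauer induction needs the Galois closure of our extension. We average over many linearly disjoint extensions instead. The second is that the zeta functions of these extensions might have exceptional zeros, and Stark's bound \cite{St} is too weak in large degree. We choose the extensions at random and show that many of them have too many small primes for this to happen. The use of roots of random polynomials modulo $p$ alongside Dedekind zeta functions goes back to Breuillard and Varj\'u \cite{BV}.

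\subsection{Outline of the paper}
We state Theorems \ref{main} and \ref{pot} in \S\ref{defs}, and deduce the first from the second in \S\ref{analytic}. The totally real points are constructed in \S\ref{points}, and they are used to prove automorphy in \S\ref{automorphy}. In \S\ref{fields} we select the fields and finish the proof of Theorem \ref{pot}. We comment on the size of the error term in \S\ref{remarks}.

\subsection{Definitions and statements}\label{defs}
From now on $F\subset\C$ is an imaginary CM field of degree $d$, and $E/F$ has no complex multiplication over $\overline F$. The letter $C$ denotes a positive constant depending only on $F$, which may change from line to line. Implied constants may depend on $E$. We write $G_K$ for the absolute Galois group of a number field $K$, and $\disc K$ for the absolute value of its discriminant.

Let $F'$ be a CM field and $\iota:\overline\Q_p\to\C$ an isomorphism. Harris, Lan, Taylor and Thorne, and Scholze, attach a Galois representation $r_\iota(\pi)$ to each regular algebraic cuspidal automorphic representation $\pi$ of $GL(m+1)$ over $F'$. For an elliptic curve $A/F'$, we say that $\Sym^mA$ is \emph{automorphic over} $F'$ if
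$$\Sym^mH^1(A_{\overline\Q},\overline\Q_p)\cong r_\iota(\pi)$$
for such a $\pi$ of weight zero. The Frobenius polynomials are rational, so this does not depend on $(p,\iota)$.

By Varma's theorem \cite{Va}, $r_\iota(\pi)$ is compatible with the local Langlands correspondence up to semisimplification at every finite place not above $p$. Varying $p$ covers all finite places. In particular, if $A$ has good reduction at $\fP$, then $\pi_\fP$ is unramified with Satake parameters $e^{i(m-2h)\theta_\fP}$, $0\le h\le m$. Indeed, Frobenius eigenvalues of equal absolute value allow no monodromy operator.

\begin{theorem}\label{main}
There is a constant $\delta>0$, depending only on $F$, such that
$$\pi_I(x)=\mu(I)\Li(x)+O_E\left(\frac{\Li(x)}{(\log\log x)^\delta}\right)$$
for all $x\ge3$ and all intervals $I\subseteq[0,\pi]$.
\end{theorem}

\begin{theorem}\label{pot}
Let $M$ be an integer, sufficiently large in terms of $E$. There are an integer $n\le\exp(M^C)$ and $J=nM^2$ CM extensions $F_1,\dots,F_J$ of $F$, of degree $n$ and pairwise linearly disjoint over $F$, such that for each $i$:
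\begin{itemize}
\item[(i)] $\log\disc F_i\le\exp(M^C)$;
\item[(ii)] $\Sym^mE$ is automorphic over $F_i$ for $1\le m\le4M$;
\item[(iii)] $\zeta_{F_i}(\sigma)\ne0$ for $1-\exp(-M^C)\le\sigma<1$.
\end{itemize}
\end{theorem}

\section{Proof of Theorem \ref{main}}\label{analytic}
In this section we assume Theorem \ref{pot}. We put $Q=\exp(M^C)$, where $C$ will be increased finitely many times, and
$$\chi_m(\theta)=\frac{\sin((m+1)\theta)}{\sin\theta}.$$
Sums over primes omit those lying above the bad primes of $E$.

\subsection{Cancellation over the extensions}
The first Lemma is a prime number theorem for the symmetric powers. As in Hoffstein and Ramakrishnan \cite{HR}, the higher symmetric powers rule out exceptional zeros.

\begin{lemma}\label{pnt}
Let $F'$ be one of the fields $F_i$. For $1\le m\le M$ and $\log x\ge Q^4$, we have
$$\sum_{|\fP|\le x}\chi_m(\theta_\fP)\ll\frac{x}{(\log x)^3},$$
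where $\fP$ runs over the primes of $F'$.
\end{lemma}

\begin{proof}
For $1\le j\le4M$ let $\pi_j$ correspond to $\Sym^jE$ over $F'$, and let $\pi_0$ be the trivial character. The shifts in the gamma factors of $L(s,\pi_j)$ lie in $[0,j/2]$. At a bad prime, the conductor exponent of $\pi_j$ is at most $j+1$ plus the Swan conductor of $\Sym^jH^1$. This is at most $(j+1)(1+f_\fP)$, where $f_\fP$ is the conductor exponent of $E/F'$, and $f_\fP$ is bounded by a constant times the absolute ramification index. Thus the logarithm of the analytic conductor of $L(s,\pi_j)$ is at most $Q$.

Put
$$\cD_j(s)=\sum_{\fP}\sum_{r\ge1}\frac{\chi_j(r\theta_\fP)\log|\fP|}{|\fP|^{rs}}.$$
The local roots at bad primes have size at most $|\fP|^{1/2}$. Hence $\cD_j(s)=-\frac{L'}{L}(s,\pi_j)+O(Q)$ for $\Re s\ge3/4$. For $s=\sigma+i\tau$ with $1<\sigma\le2$, the Hadamard product gives
\begin{equation}\label{hadamard}
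\Re\cD_j(s)+\sum_\rho\Re\frac1{s-\rho}\le\frac{\mathbf 1_{j=0}}{\sigma-1}+O(Q\log(|\tau|+3)).
\end{equation}
See \cite[\S5.3]{IK}, and \cite[\S2.1]{Li} for the uniformity in the degree. Every nontrivial zero $\rho$ contributes positively, so any of them may be discarded.

By the Clebsch--Gordan formula,
$$0\le\big(\chi_m(\theta)+(1+\chi_{2m}(\theta))\cos\phi\big)^2=\sum_{j=0}^{4m}\sum_{h=0}^2c_{j,h}\chi_j(\theta)\cos h\phi,$$
where $c_{j,h}\ge0$, $\sum_hc_{0,h}=3$, $c_{m,1}=4$ and $\sum_{j,h}c_{j,h}\le(3m+3)^2$. Let $\beta+i\gamma$ be a nontrivial zero of $L(s,\pi_m)$. Then $\sum c_{j,h}\Re\cD_j(\sigma+ih\gamma)\ge0$, and \eqref{hadamard} gives
$$\frac4{\sigma-\beta}\le\frac3{\sigma-1}+O(M^2Q\log(|\gamma|+3)).$$
Take $\sigma-1$ to be a small multiple of $1/(M^2Q\log(|\gamma|+3))$. After enlarging $Q$, we find that $\beta\le1-2/(Q\log(|\gamma|+3))$.

The partial fraction expansion \cite[Proposition 5.7]{IK} now gives
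$$\cD_m(s)\ll Q^2\log^2(|\tau|+3)\qquad\text{for }\sigma\ge1-\frac1{Q\log(|\tau|+3)}.$$
The coefficient of $v^{-s}$ in $\cD_m(s)$ has size at most $Q\Lambda(v)$. Perron's formula, truncated at height $\exp(\sqrt{\log x})$, bounds the sum of these coefficients up to $x$ by
$$\ll Q^3x(\log x)^3\exp\left(-\frac{\sqrt{\log x}}{2Q}\right).$$
Proper prime powers contribute $O(Q\sqrt x)$. The Lemma follows by partial summation over $[\sqrt x,x]$.
\end{proof}

\subsection{Proof of the theorem}
We use the prime ideal theorem of Lagarias and Odlyzko \cite{LO}. If $K\ne\Q$ has degree $n_K$ and $\log x\gg n_K(\log\disc K)^2$, then the number of primes of $K$ of norm at most $x$ is
\begin{equation}\label{pit}
\Li(x)-\Li(x^\beta)+O\big(x\exp(-c\sqrt{(\log x)/n_K})\big).
\end{equation}
The constants are absolute, and the second term occurs only if $\zeta_K$ has an exceptional real zero $\beta$.

\begin{proof}
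We may suppose that $J$, and the degrees and logarithmic discriminants of all the fields $F_iF_j$, are at most $Q$. Let $\log x\ge Q^4$. Below, $\fp$ runs over the good primes of $F$ of norm at most $x$ that are unramified in every $F_i$. This omits $O(Q^2)$ primes.

Let $r_i(\fp)$ be the number of primes of $F_i$ of residue degree one over $\fp$. These primes have angle $\theta_\fp$. For $i\ne j$, linear disjointness shows that $r_i(\fp)r_j(\fp)$ is the corresponding number for $F_iF_j$. Each of these fields has $O(Q\sqrt x)$ primes of higher residue degree and norm at most $x$. Therefore Lemma \ref{pnt}, \eqref{pit} and property (iii) give
$$\sum_\fp r_i(\fp)\chi_m(\theta_\fp)=\mathbf 1_{m=0}\Li(x)+O\left(\frac{x}{(\log x)^3}\right)\qquad(0\le m\le M),$$
and
$$\sum_\fp r_i(\fp)r_j(\fp)\le\Li(x)+O\left(\frac{x}{(\log x)^3}\right)\qquad(i\ne j).$$
In the second estimate we have dropped the exceptional term, which is negative.

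Put $w=J^{-1}\sum_ir_i$. Expanding the square and using $r_i^2\le nr_i$, we get
$$\sum_\fp(w(\fp)-1)^2\le\frac nJ\Li(x)+O\left(\frac x{(\log x)^3}\right)\ll\frac{\Li(x)}{M^2}.$$
Hence $\sum_\fp|w(\fp)-1|\ll\Li(x)/M$ by Cauchy's inequality.

Selberg's polynomials \cite[Chapter 1]{Mo} give a majorant and a minorant for the indicator of $I$ of the form $\sum_{m=0}^Mb_m\chi_m$, with $b_0=\mu(I)+O(1/M)$ and $b_m\ll1$. Summing these against $w\ge0$, we obtain
$$\pi_I(x)=\sum_{\theta_\fp\in I}w(\fp)+O\left(\frac{\Li(x)}M\right)=\mu(I)\Li(x)+O\left(\frac{\Li(x)}M\right).$$
For large $x$ we take $M=\lfloor(\frac14\log\log x)^{1/C}\rfloor$, and the theorem follows.
\end{proof}

\section{Totally real points on twisted modular curves}\label{points}
We first make two choices depending only on $F$. Let $E_0/\Q$ be an elliptic curve without complex multiplication, with integral invariant $j_0>2000$, such that the image of $G_{F(\zeta_3)}$ on $E_0[3]$ is $SL_2(\F_3)$. Such a curve exists by Hilbert's irreducibility theorem. Let $\alpha$ be an algebraic integer generating $F$, all of whose conjugates have absolute value greater than $20$.

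Now let $M$ be large. Choose distinct primes $\ell,\ell'\in[10M,20M]$ such that $E$ and $E_0$ have good ordinary reduction at all places of $F$ above $\ell\ell'$, and such that $G_F$ has full image on $E[\ell]$ and on $E_0[\ell']$. This is possible among the primes that split completely in $F$, by Serre's open image theorem \cite{Se1} and because supersingular primes have density zero \cite{Se2}.

Put $N=\ell\ell'$ and $D=|SL_2(\Z/N\Z)/\{\pm1\}|^d$. Let $\Omega$ be the Galois closure over $\Q$ of $F(E[\ell],E_0[3\ell'])$. It is ramified only at $\ell$, $\ell'$ and a fixed finite set of primes. By Hensel's bound for the different \cite[\S1]{Se2}, both $[\Omega:\Q]$ and $\log\disc\Omega$ are at most $N^C$.

The aim of this section is the following result.

\begin{proposition}\label{poly}
There are an even integer $k\ge D^2$ with $n=kD\le\exp(N^C)$, and an absolutely irreducible polynomial $P\in\Z[T,Y]$, with the following properties. The polynomial $P$ is monic of degree $D$ in $Y$, involves only monomials $T^iY^j$ with $i+kj\le n$, and has coefficients of size at most $\exp\exp(N^C)$.

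Moreover, let $b\in\Q[T]$ have degree less than $k$, with coefficients of absolute value at most $1$ whose numerators in lowest terms are divisible by $N$. Then $P(T,b(T))$ has degree $n$ and has $n$ distinct real roots. For each root $\vartheta$ there is an elliptic curve $A$ over $F(\vartheta)$, with good ordinary reduction at all places above $N$, such that
\begin{equation}\label{congruences}
A[\ell]\cong E[\ell]\quad\text{and}\quad A[\ell']\cong E_0[\ell']
\end{equation}
as $G_{F(\vartheta)}$-modules.
\end{proposition}

\subsection{The curve and its functions}
Let $X/F$ be the compactified fine moduli curve of elliptic curves $A$ with isomorphisms \eqref{congruences} that respect the Weil pairings. For each embedding $\sigma$ of $F$, the conjugate $X^\sigma$ becomes isomorphic to $X(N)$ over $\Omega$, compatibly with $j$. We map $X$ to $\mathbb P^1$ by
$$t=\alpha+\frac1{j-j_0}.$$
The branch points for $X^\sigma$ are $\sigma\alpha$, $\sigma\alpha-1/j_0$ and $\sigma\alpha-1/(j_0-1728)$. A nonzero rational number of absolute value less than $1$ is not an algebraic integer, so these form a set $\cB$ of $3d$ distinct points. They are nonreal and lie in $|t|>19$.

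Let $Z$ be the fibre product of the $d$ curves $X^\sigma$ over the $t$-line. It descends to $\Q$, as the Weil restriction of $X$ along $\mathbb P^1_F\to\mathbb P^1_\Q$. The curve $Z$ is smooth, since at most one factor ramifies over any point. The map $t:Z\to\mathbb P^1$ has degree $D$ and is unramified outside $\cB$.

Its monodromy is the reduction modulo $N$ of a fixed homomorphism
\begin{equation}\label{monodromy}
\pi_1(\C\setminus\cB,0)\longrightarrow PSL_2(\Z)^d.
\end{equation}
This homomorphism is surjective. Indeed, it surjects on each factor, and the loops about the branch points of $X^\sigma$ normally generate the $\sigma$-factor and are trivial in the others. Hence $Z$ is geometrically connected. Its genus $g$ satisfies $1\le g\le3dD$.

Since $F$ is totally imaginary, $Z$ has a real point above $t=0$. This point extends to a holomorphic section $z(t)\in Z(\C)$ on $|t|\le10$, which is real for real $t$.

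Let $H$ be the divisor of poles of $t$, and let $\cV_k=H^0(Z,kH)$, a $\Q$-vector space of dimension at most $kD+1$. For $f\in\cV_k\otimes\C$ put
$$\|f\|_k=\sup_{Z(\C)}\frac{|f|}{(1+|t|)^k}.$$
Our first need is a supply of small integral functions.

\begin{lemma}\label{basis}
For $k\ge2d$, the space $\cV_k$ has a basis of functions $f$ that are integral over $\Z[t]$ and satisfy $\|f\|_k\le\exp(N^C)$.
\end{lemma}

\begin{proof}
Let $W=(j-j_0)\Delta$, where $\Delta$ is the discriminant form. Then $H^0(X^\sigma_\C,2t^*\infty)$ consists of the quotients $G/W^2$ with $G\in M_{24}(\Gamma(N))$. By Khuri-Makdisi \cite{KM}, for $N\ge3$ every modular form of weight at least $2$ on $\Gamma(N)$ is a polynomial in the Eisenstein series of weight one. For $0\le a,b<N$, not both zero, we normalize these series as
$$2N\Big(c_{a,b}+\sum_{u,v\ge1}\big(\mathbf 1_{u\equiv a}\zeta_N^{bv}-\mathbf 1_{u\equiv-a}\zeta_N^{-bv}\big)q^{uv/N}\Big).$$
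The congruences are modulo $N$, and
$$c_{a,b}=\frac12-\frac aN\quad(a\ne0),\qquad c_{0,b}=\frac{1+\zeta_N^b}{2(1-\zeta_N^b)}.$$
These series have coefficients in $\Z[\zeta_N]$. They are permuted by $SL_2(\Z)$ and by Galois conjugation, and they are $O(N^3)$ on the standard fundamental domain.

Let $G$ be a product of $24$ of them. The $i$th elementary symmetric function of the translates of $G$ under $SL_2(\Z/N\Z)$ has level one and weight $24i$. It is therefore a $\Z[\zeta_N]$-combination of the forms $W^{2i-r}\Delta^r$. Since $\Delta/W=t-\sigma\alpha$, the function $G/W^2$ is integral over $\Z[t]$. Also $|W|+|\Delta|\gg1$ on the fundamental domain, so
$$|G/W^2|\le N^C(1+|t|)^2.$$
The Galois conjugates of this function satisfy the monic equations attached to the conjugates of $G$ and $\sigma\alpha$, and so they obey the same bound.

The degree of $t$ on $X^\sigma$ exceeds the degree of a canonical divisor, so $H^1(X^\sigma,t^*\infty)=0$. Thus $(t_*\mathcal O_{X^\sigma})(2)$ is a direct sum of line bundles of nonnegative degree on $\mathbb P^1$. For such bundles, multiplication of global sections is surjective. Over $\Omega$ we have $t_*\mathcal O_Z=\bigotimes_\sigma t_*\mathcal O_{X^\sigma}$. Hence $\cV_k\otimes\Omega$ is spanned by the products
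$$h=t^i\prod_\sigma h_\sigma\qquad(0\le i\le k-2d),$$
where $h_\sigma$ is one of the functions $G/W^2$ on $X^\sigma$.

By Minkowski's second theorem, $\Omega$ has a $\Q$-basis of algebraic integers $\omega$ whose conjugates have size at most $(\disc\Omega)^{1/2}$. The traces $\mathrm{Tr}_{\Omega/\Q}(\omega h)$ span $\cV_k$, and they are integral and of the required size.
\end{proof}

Next we show that a function cannot be too small on the real arc $z([-1,1])$.

\begin{lemma}\label{propagate}
For $k\ge1$ and $f\in\cV_k\otimes\C$,
$$\|f\|_k\le\exp(kN^C)\max_{-1\le t\le1}|f(z(t))|.$$
\end{lemma}

\begin{proof}
Fix $R_0$ with $\cB\subset\{|t|<R_0-1\}$. Assume that $f\ne0$, and let $S$ be the maximum of $|f|$ above $|t|=R_0$, attained at $z_1$. The maximum principle for $f$ and for $f/t^k$ gives $|f|\le S\max(1,|t|/R_0)^k$. In particular $\|f\|_k\le S$.

Fix loops in $|t|\le R_0$ that generate $\pi_1(\C\setminus\cB,0)$. By Selberg's $3/16$ theorem, the Cayley graphs of $SL_2(\Z/N\Z)$ with respect to fixed generators of $SL_2(\Z)$ are expanders \cite[\S4.4]{Lu}, so they have diameter $O(\log N)$. Since \eqref{monodromy} is surjective, we can join $z(0)$ to $z_1$ by lifting at most $C\log N$ of the loops, then the segment $[0,R_0]$, and then an arc of $|t|=R_0$. All these paths keep a distance greater than $3\eta$ from $\cB$, for some fixed $0<\eta<1$.

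The function $\phi=f/(2^kS)$ is bounded by $1$ above $|t|\le2R_0$. Let $\epsilon$ be its maximum modulus on $z([-1,1])$. The two constants theorem gives $|\phi(z(t))|\le\epsilon^c$ for $|t|\le1$, with $c>0$ absolute. If $|\phi|\le\epsilon'$ on a disc of radius $\eta$ centred on our path, then the three circles theorem gives $|\phi|\le(\epsilon')^{1/3}$ on the concentric disc of radius $2\eta$. We may thus advance a distance $\eta$ along the path at the cost of a cube root. After at most $C\log N$ steps we reach
$$2^{-k}=|\phi(z_1)|\le\epsilon^{N^{-C}},$$
which proves the Lemma.
\end{proof}

\subsection{A totally real divisor}
We can now quantify the argument on the Jacobian.

\begin{lemma}\label{divisor}
There are an even $k\ge D^2$ with $n=kD\le\exp(N^C)$, and a function $f_0\in\cV_k\otimes\R$, whose divisor of zeros is $z(x_1)+\dots+z(x_n)$. Here $-2\le x_1<\dots<x_n\le2$ and $x_{i+1}-x_i\ge\exp(-N^C)$.
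\end{lemma}

\begin{proof}
For a real holomorphic differential $\omega$ on $Z$, write $z^*\omega=w(t)\,dt$. Take a basis $\omega_1,\dots,\omega_g$ of these, and choose $t_1,\dots,t_g\in[-1,1]$ to maximize $|\det(w_i(t_j))|$. The maximum is nonzero since $Z$ is connected. After a change of basis we have $w_i(t_j)=\mathbf 1_{i=j}$, and maximality gives $|w_i|\le1$ on $[-1,1]$.

We claim that there is an integer $R$ with $D\le R\le\exp(N^C)$ such that $|w_i'|\le R$ on $[-2,2]$, and such that every point of $Z(\C)$ is joined to $z(0)$ by a path along which $|\int\omega_i|\le R$ for all $i$. To see this, remove fixed small discs about the points of $\cB\cup\{\infty\}$. Apply Lemma \ref{propagate} to the function
$$\frac{\omega_i}{dt}\prod_{\beta\in\cB}(t-\beta)\in\cV_{3d}\otimes\C.$$
It shows that $|\omega_i/dt|\le\exp(N^C)$ above the remaining region, and Cauchy's estimate then bounds $w_i'$. Every point above that region is joined to $z(0)$ by a path above the region of $|dt|$-length at most $C\log N$. Each component above a removed disc is a disc whose boundary has length at most $CD$. There we apply the maximum principle to a primitive of $\omega_i$, and the claim follows.

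We use the maximum norm on $\C^g$. Put $\varrho=1/(4gR)$, and for real $y$ with $|y|\le\varrho$ define
$$\Phi(y)=\Big(\sum_{j=1}^g\int_{t_j}^{t_j+y_j}w_i(t)\,dt\Big)_{1\le i\le g}.$$
The map $\Phi(y)-y$ has Lipschitz constant at most $gR\varrho=1/4$. By the contraction principle, $\Phi$ takes every real value of norm at most $\varrho/2$.

Let $h=16g^2R^2$, $k=2hg$ and $e=2hD$, so that $ge=kD=n$. The divisor
$$\mathfrak d=h\Big(gH-D\sum_{j=1}^gz(t_j)\Big)$$
is real and has degree zero. By Jacobi inversion, it is equivalent to a divisor $\sum_{j\le g}(z_j-z(0))$ with $z_j\in Z(\C)$. So its Abel--Jacobi image has a representative $\xi_0\in\C^g$ with $|\xi_0|\le gR$. As $\mathfrak d$ is real, $\overline{\xi_0}$ is also a representative. Therefore the real vector $\xi=\xi_0+\overline{\xi_0}$ represents
$$2\mathfrak d=kH-e\sum_jz(t_j),$$
and $|\xi/e|\le\varrho/4$. For $1\le a\le e$ we may now solve
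$$\Phi(y^{(a)})=\frac\xi e+\Big(a-\frac{e+1}2\Big)\frac{\varrho}{2e}(1,\dots,1).$$
The right hand sides add up to $\xi$. By Abel's theorem, $\sum_{j,a}z(t_j+y_j^{(a)})$ is linearly equivalent to $kH$. Both divisors are real, so the function $f_0$ giving the equivalence may be taken real.

Finally we check the spacing. The Lipschitz bound gives $|y^{(a+1)}-y^{(a)}|\le2\varrho/(3e)$, and then $y_j^{(a+1)}-y_j^{(a)}\ge\varrho/(3e)$ for each $j$. For $i\ne j$ the mean value theorem gives $|t_i-t_j|\ge1/R\ge4\varrho$. Thus all $n$ points $t_j+y_j^{(a)}$ are at least $\varrho/(3e)$ apart.
\end{proof}

\subsection{Proof of Proposition \ref{poly}}
It remains to approximate $f_0$ by a function defined over $\Q$.

\begin{proof}
Normalize so that $\|f_0\|_k=1$, and write $f_0(z(t))=\phi(t)\prod_i(t-x_i)$. Then $\phi$ is holomorphic and nonzero on $|t|\le10$, and the maximum principle gives $|\phi|\le11^k8^{-n}\le1$ there. By Lemma \ref{propagate}, we have $-\log|\phi|\le\exp(N^C)$ somewhere on $[-1,1]$. By Harnack's inequality, a bound of this form holds throughout $[-3,3]$.

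Let $u_0=-3$, $u_n=3$, and $u_i=(x_i+x_{i+1})/2$ for $0<i<n$. The values $f_0(z(u_i))$ alternate in sign, and we have just seen that they have size at least $\exp(-\exp(N^C))$.

For $\lambda>0$, expand $\lambda f_0/N$ in the basis of Lemma \ref{basis} and round the coefficients to integers. This gives a function $f_1\in\cV_k$ that is integral over $\Z[t]$. Put
$$f=1+Nf_1.$$
Then $\|f-\lambda f_0\|_k\le\exp(N^C)$, independently of $\lambda$. So for a suitable $\lambda\le\exp\exp(N^C)$, the values $f(z(u_i))$ alternate in sign and have size greater than $3^k$.

Let $P(t,Y)$ be the characteristic polynomial of $f$ over $\Q(t)$. Its coefficients are integers, because $f$ is integral over $\Z[t]$. The bound $|f|\le\|f\|_k(1+|t|)^k$ gives the restriction on the monomials. By Cauchy's formula, the coefficients have size at most $(1+2^k\|f\|_k)^D$.

Let $b$ be as in the Proposition. Since $|b(u_i)|<3^k$, the function $f-b(t)$ vanishes on each of the $n$ arcs $z((u_{i-1},u_i))$. It is a nonzero element of $\cV_k$, so these are all its zeros. Hence the norm $P(T,b(T))$ of $b(t)-f$ has degree $n$ and has $n$ distinct real roots. In particular $P(T,0)$ is squarefree. But $P$ is a power of the minimal polynomial of $f$ over $\overline\Q(t)$, so $P$ is absolutely irreducible.

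Above a root $\vartheta$ there is exactly one zero $z_\vartheta$ of $f-b(t)$, so $z_\vartheta$ is defined over $\Q(\vartheta)$. Its image in $X(F(\vartheta))$ is not a cusp, as $\vartheta\ne\alpha$. It therefore gives a curve $A$ satisfying \eqref{congruences}.

Let $v$ be a place of $F(\vartheta)$ above $N$. If $\vartheta$ were integral at $v$, then $f_1(z_\vartheta)$ would be too, and $1=b(\vartheta)-Nf_1(z_\vartheta)$ would vanish modulo $v$. So $\vartheta$ is not integral at $v$, and
$$j(A)=j_0+\frac1{\vartheta-\alpha}\equiv j_0\pmod v.$$
Thus $A$ has potentially good ordinary reduction at $v$. By \eqref{congruences}, inertia acts trivially on $A[\ell']$ if $v\mid\ell$, and on $A[\ell]$ if $v\mid\ell'$. The reduction is therefore good, by Serre and Tate \cite[\S2]{ST}.
\end{proof}

\section{Automorphy of the symmetric powers}\label{automorphy}
We will use the following case of \cite[Theorem 6.1.2]{ACC}.

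\medskip
\noindent{\bf Ordinary automorphy lifting.} Let $F'$ be an imaginary CM field and let $p>m+1$. Let $\rho:G_{F'}\to GL_{m+1}(\overline\Q_p)$ be continuous, unramified almost everywhere, and potentially semistable and ordinary of weight zero at all places above $p$. Suppose that:
\begin{itemize}
\item[(a)] $\overline\rho$ is absolutely irreducible and $\overline\rho(G_{F'(\zeta_p)})$ is enormous;
\item[(b)] $\overline\rho$ is decomposed generic;
\item[(c)] some element of $G_{F'}\setminus G_{F'(\zeta_p)}$ has scalar image under $\overline\rho$;
\item[(d)] $\overline\rho\cong\overline{r_\iota(\pi)}$ for an $\iota$-ordinary regular algebraic cuspidal $\pi$.
\end{itemize}
Then $\rho\cong r_\iota(\Pi)$ for a regular algebraic cuspidal $\Pi$ of weight zero.
\medskip

Condition (b) asks for a prime $r\ne p$, split completely in $F'$, such that at each place above $r$ the representation $\overline\rho$ is unramified and its Frobenius eigenvalues satisfy $\lambda_i/\lambda_j\ne r$ for $i\ne j$. This involves the Galois closure of $F'$, over which we have little control. The next Lemma shows that none is needed.

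\begin{lemma}\label{bigimage}
Let $A$ be $E$ or $E_0$, viewed over $F$. For all sufficiently large $p$, and for every CM field $K\supseteq F$ that is Galois over $\Q$, the image of $G_K$ on $A[p]$ contains $SL_2(\F_p)$.
\end{lemma}

\begin{proof}
The image is normal in the image of $G_F$, which is $GL_2(\F_p)$ for large $p$. If the Lemma fails, it therefore consists of scalars. Let $\kappa$ be complex conjugation. Since $\kappa$ is central in $\mathrm{Gal}(K/\Q)$, the elements $\gamma$ and $\kappa\gamma\kappa$ then act on $A[p]$ in the same way up to a scalar, for every $\gamma\in G_F$.

Suppose first that $A$ and $A^\kappa$ are not isogenous over $\overline\Q$. By \cite[Th\'eor\`eme 6]{Se1} and Faltings' isogeny theorem, the image of $G_F$ on $A[p]\times A^\kappa[p]$ contains $SL_2(\F_p)^2$ for large $p$. This is a contradiction, since $\gamma$ acts on $A^\kappa[p]$ as $\kappa\gamma\kappa$ acts on $A[p]$.

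Otherwise fix an isogeny $\varphi:A^\kappa\to A$. The group of homomorphisms has rank one, so $\varphi\gamma=\pm\gamma\varphi$ for $\gamma\in G_F$. The map $\psi=\varphi\circ\kappa$ is an antiholomorphic endomorphism of $A(\C)$, and $\psi\kappa\gamma\kappa=\pm\gamma\psi$ on $A[p]$. If $p\nmid2\deg\varphi$, it follows that $\psi$ is central in $PGL_2(\F_p)$, and hence scalar. But on $H_1(A(\C),\Z)$ the map $\psi$ has trace zero and determinant $-\deg\varphi$. This is again a contradiction.
\end{proof}

We can now pass automorphy from $E_0$ to $E$.

\begin{lemma}\label{switch}
Let $\vartheta$ be a root of $P(T,b(T))$ as in Proposition \ref{poly}, and suppose that $\Q(\vartheta)$ is linearly disjoint from $\Omega$. Then $\Sym^mE$ is automorphic over the CM field $F'=F(\vartheta)$ for $1\le m\le4M$.
\end{lemma}

\begin{proof}
The field $\Q(\vartheta)$ is totally real, so $F'$ is CM. By disjointness, $G_{F'}$ and $G_F$ have the same image in $\mathrm{Gal}(\Omega/\Q)$.

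Let $(A_*,p)$ be $(E,\ell)$ or $(E_0,\ell')$. We check (a), (b) and (c) for $\overline\rho=\Sym^m(A_*[p]^\vee)$. The image of $G_{F'(\zeta_p)}$ is $\Sym^mSL_2(\F_p)$. As $p>2m+3$, this is absolutely irreducible and enormous \cite[\S7.1]{ACC}. An element acting on $A_*[p]$ as the scalar $2$ has determinant $4\ne1$, which gives (c).

For (b), let $K$ be the Galois closure of $F'(\zeta_p)$ over $\Q$. It is a CM field. By Lemma \ref{bigimage} and conjugation, $G_K$ surjects onto $PSL(A_*^\sigma[p])$ for every embedding $\sigma$ of $F$. By Goursat's lemma, its image in the product of these simple groups is a product of twisted diagonals. So some $\gamma\in G_K$ has order $(p-1)/2$ in every factor.

Take a large prime $r$ whose Frobenius class in the compositum of $K$ and the fields $\sigma F(A_*^\sigma[p])$ is that of $\gamma$. Then $r$ splits completely in $F'$, and $r\equiv1\pmod p$. At each place above $r$, the ratio of the two Frobenius eigenvalues on $A_*[p]$ has order $(p-1)/2>m$. The eigenvalues on $\overline\rho$ are therefore distinct, and (b) follows.

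An elliptic curve over a totally real field $K^+$ is modular if its mod $3$ representation is absolutely irreducible on $G_{K^+(\zeta_3)}$ \cite[Theorem 3]{FLS}. This applies to $E_0$ over the maximal totally real subfield of $F'$. By \cite[Theorem A]{NT2}, all symmetric powers of a non-CM Hilbert modular form of regular weight are cuspidal automorphic. The quadratic base changes \cite{AC} to $F'$ are cuspidal, as the Galois representations remain irreducible. Thus $\Sym^mE_0$ is automorphic over $F'$.

Now consider any elliptic curve over $F'$ with good ordinary reduction above $p$. Its representation $\Sym^mH^1$ is crystalline and ordinary of weight zero. If it corresponds to $\pi$, then by \S\ref{defs} each $\pi_\fP$ with $\fP\mid p$ is unramified. Moreover, its Satake parameters multiplied by $|\fP|^{m/2}$ have the same $p$-adic valuations as $1,|\fP|,\dots,|\fP|^m$. Hence $\pi$ is $\iota$-ordinary \cite[\S2]{Th}.

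We may therefore apply the lifting theorem twice, with the curve $A$ of Proposition \ref{poly}. With $p=\ell'$, it carries automorphy from $\Sym^mE_0$ to $\Sym^mA$. With $p=\ell$, it carries automorphy from $\Sym^mA$ to $\Sym^mE$.
\end{proof}

\section{Proof of Theorem \ref{pot}}\label{fields}
Let $P$, $k$ and $n$ be as in Proposition \ref{poly}, and let $J=nM^2$. The height of a polynomial will mean the largest absolute value of a coefficient. Fix $B=\exp(N^C)$ so large that $P$ has height at most $e^B$, and that $J$, $dn$, $[\Omega:\Q]$ and $\log\disc\Omega$ are at most $B$. Put
$$U=\lceil\exp(B^5)\rceil,\qquad y=U^{k/200}.$$
Let $\cA$ be the set of polynomials $a_0+\dots+a_{k-1}T^{k-1}$ with integers $1\le a_i\le U$. For $a\in\cA$ define
$$P_a(T)=(NU+1)^DP\left(T,\frac{Na(T)}{NU+1}\right)\in\Z[T].$$
Proposition \ref{poly} applies with $b=Na/(NU+1)$. Thus $P_a$ has degree $n$ and distinct real roots, and its leading coefficient does not depend on $a$. Its height is at most $U^{2D}<y$, so its discriminant has size at most $U^{5nD}$.

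If $P_a$ is irreducible over $F$, we put $F_a=F[T]/(P_a)$. The discriminant of $\Q[T]/(P_a)$ divides that of $P_a$, and so
\begin{equation}\label{discbound}
\disc F_a\le U^{6dnD}\le\exp(B^8).
\end{equation}

\subsection{Small primes and exceptional zeros}
It is a familiar principle that an exceptional zero makes primes scarce. We need a version for primes well below the discriminant, uniform in the degree.

\begin{lemma}\label{siegel}
Let $K$ be a number field of degree $n_K$. Let $y\ge2$ and $0<\Sigma\le1$, and suppose that
$$\sum_{y<|\fP|\le y^2}\frac1{|\fP|}\ge\Sigma.$$
Let $r$ be a positive integer with $V=y^r\ge((2n_K)^{n_K}\disc K)^{C_0}$, where $C_0$ is a large absolute constant. If $\zeta_K(\beta)=0$ with $3/4\le\beta<1$, then
$$(1-\beta)\log V+V^{-1/4}\gg\left(\frac\Sigma{4r}\right)^r,$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
We may assume that $(1-\beta)\log V\le1$. Put
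$$S(x)=\sum_\fa\frac{e^{-|\fa|/x}}{|\fa|^\beta}=\frac1{2\pi i}\int_{(1)}\zeta_K(\beta+s)\Gamma(s)x^s\,ds,$$
and move the contour to $\Re s=-1/2$. The pole at $s=0$ is cancelled by the zero. On the new line, the convexity bound gives $|\zeta_K(\beta+s)|\le(c(|s|+2))^{n_K}\disc K$ with $c$ absolute. So for $x\ge V$ we have $S(x)=\lambda x^{1-\beta}+O(V^{-1/4})$, where $\lambda$ does not depend on $x$. Since $S(V)\ge1/2$, it follows that
\begin{equation}\label{increment}
S(V^4)-S(V)\ll\big((1-\beta)\log V+V^{-1/4}\big)S(V).
\end{equation}

Every ideal has nonnegative weight $e^{-|\fa|/V^4}-e^{-|\fa|/V}$ on the left, and the weight is at least $1/4$ when $V\le|\fa|\le V^4$. Consider the products $\fa\fP_1\cdots\fP_r$ with $|\fa|\le V^2$ and $y<|\fP_i|\le y^2$. They have norm in $[V,V^4]$. Such an ideal has at most $4r$ prime factors of norm exceeding $y$, so it arises at most $(4r)^r$ times. Hence
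$$S(V^4)-S(V)\ge\frac14\left(\frac\Sigma{4r}\right)^r\sum_{|\fa|\le V^2}\frac1{|\fa|^\beta}.$$
The last sum is at least $1$, while the terms of $S(V)$ with $|\fa|>V^2$ contribute $O(V^{-2}\zeta_K(2))=O(1)$. So the last sum is $\gg S(V)$, and comparison with \eqref{increment} proves the Lemma.
\end{proof}

To supply the primes, we show that $a(\tau)$ is well distributed modulo $p$ for most $\tau$.

\begin{lemma}\label{roots}
For every prime $p$ with $y<p\le y^2$, the polynomial $P_a$ has a root modulo $p$ for at least $|\cA|/(3n)$ elements $a\in\cA$.
\end{lemma}

\begin{proof}
Fix $\tau\in\F_p$. Let $\Lambda_\tau\subset\Z^k$ be the lattice, of index $p$, of polynomials of degree less than $k$ that vanish at $\tau$. Since $p\le U^{k/100}$, the pigeonhole principle gives a nonzero element of degree less than $k/2$ and height at most $U^{1/50}$. Its content is prime to $p$, so it has an irreducible factor $w\in\Lambda_\tau$ of some degree $e\ge1$. By Mignotte's bound, $w$ has height at most $2^kU^{1/50}\le U^{1/40}$.

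Call $\tau$ exceptional if $U^e\le p^2$. For each such $e$ there are at most $(3U^{1/40})^{2e}\le p^{1/5}$ possibilities for $w$. So there are at most $k^2p^{1/5}\le\sqrt p$ exceptional $\tau$.

Suppose that $\tau$ is not exceptional. A second use of the pigeonhole principle gives a nonzero $w_1\in\Lambda_\tau$ of degree less than $e$ and height at most $U^{1/2}$. Since $w$ and $w_1$ are coprime, the $k$ polynomials
$$T^iw\quad(0\le i<k-e),\qquad T^iw_1\quad(0\le i<e)$$
are linearly independent elements of $\Lambda_\tau$. Hence $\Lambda_\tau$ has a fundamental domain inside $[-kU^{1/2},kU^{1/2}]^k$. Comparing volumes, we see that each coset of $\Lambda_\tau$ contains at least
$$\frac{(U-1-2kU^{1/2})^k}p\ge\frac{|\cA|}{2p}$$
elements of $\cA$.

By Ruppert \cite{Ru}, an absolutely irreducible polynomial in $\Z[T,Y]$ of degree $n\ge2$ and height $\mathcal H$ stays absolutely irreducible modulo $p$ once $\log p$ exceeds an absolute multiple of $n^2\log(n\mathcal H)$. This holds for $P$, since $\log p>B^5$. By Weil's bound for possibly singular plane curves \cite{AP}, the equation $P(\tau,\upsilon)=0$ has at least $p-n^2\sqrt p$ solutions in $\F_p^2$. At most $D\sqrt p$ of them have $\tau$ exceptional.

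For each of the other solutions, at least $|\cA|/(2p)$ polynomials $a$ satisfy $Na(\tau)=(NU+1)\upsilon$, and then $P_a(\tau)=0$. So the mean number of roots of $P_a$ modulo $p$ is at least $1/3$. Since $p$ exceeds the height of $P_a$, there are never more than $n$ roots, and the Lemma follows.
\end{proof}

\subsection{Linear disjointness}
We also need Hilbert's irreducibility theorem in the form of Paredes and Sasyk \cite[Theorem 1.1]{PS}, which sharpens an earlier bound of Walkowiak. If $R\in\Z[T,u]$ is irreducible, of positive degrees at most $e$ in each variable and of height $\mathcal H$, then $R(T,u)$ is reducible over $\Q$ for
\begin{equation}\label{hilbert}
\ll2^{25e}e^{47}(1+\log\mathcal H)^6U^{1/2}
\end{equation}
integers $|u|\le U$, with an absolute implied constant.

\begin{lemma}\label{disjoint}
Let $K$ be a number field with $[K:\Q]\le B$ and $\log\disc K\le B^8$. Then $P_a$ is reducible over $K$ for at most $U^{-1/3}|\cA|$ elements $a\in\cA$.
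\end{lemma}

\begin{proof}
Fix $a_1,\dots,a_{k-1}$, and regard $P_a(T)$ as a polynomial $P^*(T,u)$ in $T$ and $u=a_0$. Up to a scalar it comes from $P$ by an automorphism of the plane, so it is absolutely irreducible. A small integral combination of the basis given by Minkowski's second theorem yields an algebraic integer $\gamma$ generating $K$, with conjugates of size at most $\exp(B^9)$. Put
$$R(T,u)=\prod_{\sigma:K\to\C}P^*(T+\sigma\gamma,u).$$
No two factors are proportional, and the Galois group permutes them transitively. So $R$ is irreducible over $\Q$.

Its degrees are at most $B^2$ and the logarithm of its height is at most $B^C$. Thus \eqref{hilbert} leaves at most $U^{2/3}$ values of $a_0$ for which $R(T,a_0)$ is reducible. If $P_a$ factors over $K$, then taking norms shows that $a_0$ is one of these values.
\end{proof}

\subsection{Proof of the theorem}
\begin{proof}
Let $\Sigma(a)$ be the sum of $1/p$ over those primes $y<p\le y^2$ that split completely in $F$ and modulo which $P_a$ has a root. We have $\Sigma(a)\le1$. By Lemma \ref{roots} and the Chebotarev density theorem, the mean of $\Sigma(a)$ is $\gg1/n$. For large $M$, the set $\cA'$ of $a$ with $\Sigma(a)\ge2n^{-2}$ therefore has at least $n^{-2}|\cA|$ elements.

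We choose $a^{(1)},\dots,a^{(J)}\in\cA'$ in turn, and put $F_i=F_{a^{(i)}}$. At step $i$ we require $P_{a^{(i)}}$ to be irreducible over $\Omega$ and over each of $F_1,\dots,F_{i-1}$. By \eqref{discbound} and Lemma \ref{disjoint}, this excludes at most $JU^{-1/3}|\cA|<|\cA'|$ polynomials, so a choice is possible. The resulting fields have degree $n$ over $F$ and are pairwise linearly disjoint over $F$. Since $N\le400M^2$, property (i) follows from \eqref{discbound}. Lemma \ref{switch} shows that the fields are CM and have property (ii).

To prove (iii), let $a=a^{(i)}$. At most $1000D^2$ primes $p>y$ divide the discriminant of $P_a$, and they contribute less than $n^{-2}$ to $\Sigma(a)$. For every other prime counted in $\Sigma(a)$, Hensel's lemma embeds $F_i$ in $\Q_p$, so $F_i$ has a prime of norm $p$. By \eqref{discbound} and the relation $n=kD$, Lemma \ref{siegel} applies to $F_i$ with $\Sigma=n^{-2}$ and some $r\le CD^2$. We have
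$$r\log(4rn^2)\le\min(N^C,B^3),\qquad V^{-1/4}\le\exp(-B^5),\qquad\log V\le B^C.$$
The term $V^{-1/4}$ is thus negligible, and every real zero $\beta<1$ of $\zeta_{F_i}$ satisfies $1-\beta>\exp(-N^C)$. This is (iii).
\end{proof}

\section{Some remarks on the rate}\label{remarks}
The second logarithm in Theorem \ref{main} comes from the exponential bounds in Theorem \ref{pot}. If these could be replaced by powers of $M$, then the argument of \S\ref{analytic} would save a power of $\log x$.

Liu \cite{Liu} has recently announced a zero-free half-plane for all Dedekind zeta functions, extending work of OpenAI. We have not used this result. It would give property (iii) directly, in place of Lemmas \ref{siegel} and \ref{roots}, but it would not change the shape of our error term. The real obstacle is the degree $n$ in Lemma \ref{divisor}, which is exponential in $M$ because of the loss in Lemma \ref{propagate}. We do not know whether the curves $X$ have suitable points over CM fields of degree polynomial in $N$.

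\end{document}
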